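# Aspherical manifolds that are not virtually triangulable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a closed aspherical topological 4-manifold none of whose finite covers is homotopy equivalent to a closed smooth manifold. For every $n\ge7$ we construct a closed aspherical $n$-manifold none of whose finite covers can be triangulated. The main tool is an asphericalization that does not change the profinite completion of the fundamental group. It also gives closed aspherical manifolds with no nontrivial finite covers in every dimension $n\ge4$.

## 1. Introduction

Does every closed aspherical manifold have a finite cover that can be triangulated? In dimension 4 this is the same as asking for a smoothable finite cover.

**Previous results.** Davis and Januszkiewicz [DJ] built a closed aspherical spin 4-manifold of signature 8, which is not smoothable by Rokhlin's theorem. Miller Eismeier [ME] observed that asphericity makes this obstruction a property of the fundamental group: every closed oriented 4-manifold with the same group and Euler characteristic inherits it. The obstruction survives in covers of odd degree but vanishes in every cover of even degree.

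Davis, Fowler and Lafont [DFL] built non-triangulable aspherical manifolds in all dimensions $n\ge6$. Lafont and Ruffoni [LR] asked whether these are virtually triangulable, and proved that their covers of odd degree are not triangulable. To my knowledge, no closed aspherical manifold was known to remain non-triangulable in all finite covers.

Nor, to my knowledge, was any closed aspherical manifold of positive dimension known to have no nontrivial finite cover. Mess [Me] gave examples whose groups are not residually finite, and there are examples with perfect groups [RT, Hil].

**New results.** Covers are assumed connected.

**Theorem A.** *There is a closed aspherical topological 4-manifold $N$ no finite cover of which is homotopy equivalent to a closed smooth manifold. In particular, no finite cover is smoothable or triangulable. More precisely, $\pi_1N$ has no proper subgroup of finite index, and every closed smooth 4-manifold $M$ with $\pi_1M\cong\pi_1N$ has $\chi(M)>\chi(N)$.*

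**Theorem B.** *For every $n\ge7$ there is a closed aspherical $n$-manifold no finite cover of which is homeomorphic to a simplicial complex.*

**Theorem C.** *Let $n\ge4$ and let $K$ be a closed connected oriented PL $n$-manifold. There is a closed aspherical PL $n$-manifold $N$ with a degree one map $N\to K$ that induces an isomorphism on profinite completions of fundamental groups. Moreover, there is a closed aspherical smooth $n$-manifold with no nontrivial finite cover.*

Thus every finitely presented group has the profinite completion of a closed aspherical 4-manifold group. The bound $n\ge4$ in Theorem C is sharp, since closed manifolds of lower dimension have residually finite groups.

Manifolds of dimension at most 3 are triangulable, and so are closed orientable 5-manifolds [Si]. The opening question is therefore answered in every dimension except 6, which I do not settle (see Remark 8.2).

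**Method.** As in [ME], we make the fundamental group carry Rokhlin's obstruction. We then alter the group so that there is no finite cover in which the obstruction could die. To do so, we redo the Davis–Januszkiewicz construction with a thickening of Higman's group in place of Freedman's contractible manifold. This produces a loop that dies in every finite quotient. Codimension-two surgeries that preserve asphericity then spread this property to all loops.

Thickening a 2-complex in order to import a group follows Davis and Mess [Me]. Section 4 uses the knot surgery piece of [FS], and the dual-torus computation familiar from Luttinger surgery [FPS]. The covering argument in Section 6 adapts [DJW].

## 2. Preliminaries

A connected subspace is *injective* if it is $\pi_1$-injective. A group is *profinitely trivial* if it has no nontrivial finite quotient. Loops are considered up to free homotopy, and $\langle\!\langle R\rangle\!\rangle$ denotes a normal closure.

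A *block* is a compact connected orientable aspherical manifold whose boundary components are aspherical and injective. A *wall* in a manifold is a closed, connected, aspherical, injective hypersurface in the interior that has a product neighbourhood. Until Section 8 all manifolds are PL, and so are smooth in dimension at most 4.

### Gluing, cutting and drilling

We use two standard facts.

* **Gluing (Whitehead).** A graph of aspherical spaces with injective aspherical edge spaces is aspherical, and its vertex spaces are injective. In particular, gluing two blocks along a boundary component gives a block.
* **Cutting.** If an aspherical manifold is cut along disjoint walls, the pieces are aspherical. Indeed, its universal cover is a tree of universal covers of the pieces, glued along contractible spaces, and Mayer–Vietoris applies.

**Lemma 2.1.** *Let $S$ be a wall in a compact aspherical manifold $Y$. Remove from $Y\times[-1,1]$ the interior of the product neighbourhood $S\times D^2$ of $S\times\{0\}$. The result is aspherical, and $Y\times\{1\}$, $Y\times\{-1\}$ and $S\times\partial D^2$ are injective in it.*

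*Proof.* The result deformation retracts to the union of $Y\times\{1\}$, $S\times\partial D^2$, and a copy of $S\times(\text{arc})$ joining them. Apply gluing. The other end is symmetric. ∎

We call this operation *drilling* $S$.

### Gromov's hyperbolization

We use the construction of [DJ, §§1, 4c]; see also [CD, §7]. It inductively defines compact manifolds $X^m$ with maps to the simplex $\Delta^m$, starting from $X^1=\Delta^1$.

Suppose $X^m$ is given. For an $m$-dimensional simplicial complex $K$, form $h(K)$ by replacing each simplex of the barycentric subdivision $K'$ by the corresponding face of $X^m$. There is a natural map $f:h(K)\to K$. For a subcomplex $L\subset K'$ put $h(L)=f^{-1}(L)$.

Let $Y^m=h(\partial\Delta^{m+1})$. A transposition of two vertices acts on $Y^m$ as a reflection. It exchanges the preimages $A$ and $A^*$ of two hemispheres. Set
$$X^{m+1}=Y^m\times[-1,1]\,\big/\,(y,1)\sim(y,-1)\quad(y\in A^*).$$
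The boundary of $X^{m+1}$ is the double of $A$, which is identified with $Y^m$. The map $Y^m\to\partial\Delta^{m+1}$ is extended over $X^{m+1}$, sending interior to interior.

There is an evident map $X^{m+1}\to Y^m\times S^1$. The group $\pi_1X^{m+1}$ is generated by $\pi_1(Y^m\times\{0\})$ and a circle $t=\{y\}\times S^1$ with $y\in\operatorname{int}A^*$.

We need the following properties from [DJ, CD].

* **(H1)** If $L$ is a connected subcomplex, then $h(L)$ is connected, aspherical and injective in $h(K)$. By compactness, this also holds for infinite complexes with the weak topology.
* **(H2)** Links are preserved, compatibly with subcomplexes. Thus $h$ preserves PL manifolds and locally flat submanifolds. A vertex of $K$ has a single preimage, which has a neighbourhood that is the cone on the original link.
* **(H3)** If $K$ is an oriented PL manifold away from at most one vertex, then so is $h(K)$. The map $f$ has degree one, and away from that vertex it pulls back the Stiefel–Whitney classes.

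Let $L$ be a pure $m$-dimensional subcomplex. By the inductive definition, $h(L)$ is a union of copies of $X^m$, one for each $m$-simplex of an iterated barycentric subdivision of $L$. We call these copies *$m$-tiles*. They are injective by (H1).

**Lemma 2.2.** *If $L$ is connected and pure, then $\pi_1h(L)\to\pi_1L$ is onto, and its kernel is normally generated by the groups of the top-dimensional tiles.*

*Proof.* Use the subdivision that indexes the tiles. The preimage of its 1-skeleton is a copy of that 1-skeleton. Attach the remaining spaces $h(\sigma)$ in order of dimension. Each is attached along the connected space $h(\partial\sigma)$. By van Kampen's theorem and induction, attaching $h(\sigma)$ and killing its group has the same effect as attaching $\sigma$. ∎

**Lemma 2.3.** *Let $K$ be a finite connected $n$-complex, $n\ge4$, that is an oriented PL manifold without boundary away from a vertex $v$ with connected link. Let $J$ be a closed aspherical manifold obtained from $h(K)$ by replacing a small cone neighbourhood of $v$ with a compact connected manifold $U$ having the same boundary. Shrink each $n$-tile by deleting a collar, so that the shrunken tiles are disjoint and miss $U$. Replace them by blocks $Z_j$ with the same boundaries.*

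*The result $J'$ is aspherical, the complement of the $Z_j$ is injective in $J'$, and*
$$\pi_1J'/\langle\!\langle\pi_1U,\ \pi_1Z_1,\ \pi_1Z_2,\dots\rangle\!\rangle\cong\pi_1K.$$

*Proof.* There is a map $J\to h(K)$ that is the identity outside $U$. The boundaries of the shrunken tiles are injective in $h(K)$, hence in $J$. Cutting and gluing give the first two claims.

The displayed quotient is obtained from the group of the complement of $U$ and the $Z_j$ by killing the groups of its boundary components. It therefore equals $\pi_1h(K)$ modulo the groups of the tiles. Apply Lemma 2.2. ∎

## 3. Sets of loops that suffice

**Definition.** Let $Y$ be a closed connected aspherical manifold. A set $R$ of loops in $Y$ *suffices for $Y$* if $Y$ is the boundary of a block $Z$ such that $\pi_1Z/\langle\!\langle R\rangle\!\rangle$ is profinitely trivial.

When $\dim Y=3$, we fix a spin structure on $Y$ and require it to extend over $Z$. Statements about a 3-dimensional product $S\times S^1$ refer to every spin structure that extends over $S\times D^2$. Statements about $\partial X^4$ refer to every spin structure that extends over $X^4$.

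If $R$ suffices and lies in the normal closure of $R'$ in $\pi_1Y$, then $R'$ suffices. Our aim is to show that the empty set suffices for $\partial X^n$.

**Lemma 3.1.** *Let $S$ be a wall in a boundary component $Y$ of a block $Z$, and let $R'$ be a set of loops in $S$. Let $W$ be a block having $S\times S^1$ as a boundary component, with $\pi_1W/\langle\!\langle R'\rangle\!\rangle$ profinitely trivial. Form $Z'$ by drilling $S$ from a collar of $Y$ and gluing in $W$.*

*Then $Z'$ is a block. Every homomorphism from $\pi_1Z'$ to a finite group that kills $R'$ factors through $\pi_1Z/\langle\!\langle\pi_1S\rangle\!\rangle$, compatibly with the maps from $\pi_1Y$.*

*In particular, if $R\cup\pi_1S$ suffices for $Y$ and $R'$ suffices for $S\times S^1$, then $R\cup R'$ suffices for $Y$.*

*Proof.* By Lemma 2.1 and gluing, $Z'$ is a block. The copies of $R'$ in $Y$ and in $\partial W$ are freely homotopic, so such a homomorphism kills $\pi_1W$. We have
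$$\pi_1Z'/\langle\!\langle\pi_1W\rangle\!\rangle=\pi_1Z/\langle\!\langle\pi_1S\rangle\!\rangle,\tag{1}$$
because both sides equal the group of the drilled manifold modulo $\pi_1(S\times S^1)$. For the last assertion in the spin case, choose $W$ for the spin structure induced from $S\times D^2\subset Z$. ∎

We call the last assertion *trading $S$ for $R'$*.

**Lemma 3.2.** *Let $S'$ be a wall in a closed orientable aspherical manifold $S$. If $\pi_1S'$ suffices for $S'\times T^2$, then $\pi_1S$ suffices for $S\times S^1$.*

*Proof.* Let $H$ be a torus with one boundary component, with standard curves $a,b$. Then $S\times H$ is a block with boundary $S\times S^1$. In the spin case, give it a product spin structure.

Take disjoint parallel copies $S_1',S_2'$ of $S'$. Drill $S_1'\times a$ and $S_2'\times b$ from disjoint product neighbourhoods of the hypersurfaces $S_1'\times H$ and $S_2'\times H$. By Lemma 2.1 and gluing, the result is aspherical and the two new boundary components are injective. The old boundary is injective because it is injective in $S\times H$. Fill the new components with blocks $W_1,W_2$ given by the hypothesis.

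Let $\rho$ be a homomorphism to a finite group that kills $\pi_1S$. The copy of $S'$ in $\partial W_i$ can be moved to the old boundary inside the product of $H$ with another parallel copy of $S'$. So $\rho$ kills $\pi_1W_i$. As in (1), $\rho$ then factors through $\pi_1(S\times H)/\langle\!\langle\pi_1S,a,b\rangle\!\rangle=1$. ∎

## 4. A block normally generated by one loop

Comparison with the translation-invariant framing identifies spin structures on $T^3$ with homomorphisms $\epsilon:\mathbb Z^3\to\mathbb Z/2$. This identification is natural under $GL_3(\mathbb Z)$. A circle factor has $\epsilon=1$ exactly when it has the bounding spin structure. Call a spin 3-torus *admissible* if $\epsilon\ne0$. All admissible tori are isomorphic, and the boundary of any spin $T^2\times D^2$ is admissible.

Let $E$ be the trefoil exterior, with meridian $m$ and longitude $\ell$. Then $E\times S^1$ is a block whose boundary has basis $m,\ell,s$, where $s$ is the circle factor. Killing $m$ kills $\pi_1E$, and so kills $\ell$. Every spin structure on the boundary with $\epsilon(\ell)=1$ extends over the block. Indeed, the structure on $E$ coming from $S^3$ has $\epsilon(\ell)=1$, and classes in $H^1(E\times S^1;\mathbb Z/2)$ change $\epsilon(m)$ and $\epsilon(s)$ freely.

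**Proposition 4.1.** *Let $T$ be an admissible 3-torus and let $c\in\pi_1T$ be primitive. There is a spin block $D$ with boundary $T\sqcup T'$, where $T'$ is another admissible 3-torus, such that $\pi_1D$ is normally generated by $c$. Consequently $\{c\}$ suffices for $T$.*

*Proof.* The last sentence follows by capping $T'$ with $E\times S^1$.

*The tori.* Let $\Sigma$ be a closed surface of genus 3. Write it as a planar surface $P$ together with three one-holed tori $H_i$, $i\in\mathbb Z/3$, carrying standard curves $a_i,b_i$. Let $a_i^\pm$ be the boundary curves of a thin annulus around $a_i$. Let $\Sigma'$ be a second copy, with primed notation. Consider these fourteen disjoint tori in $\Sigma\times\Sigma'$:

* $a_i^+\times a_i'$ and $a_i^-\times b_i'$, in $H_i\times H_i'$;
* $a_{i+1}\times a_i'^{+}$ and $b_{i+1}\times a_i'^{-}$, in $H_{i+1}\times H_i'$;
* $a_1\times a_2'$ in $H_1\times H_2'$, and $a_2\times a_3'$ in $H_2\times H_3'$.

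For each of the first twelve, call the factor marked $\pm$ the *source* and the other factor the *target*. Let $C$ be the complement of small open tubular neighbourhoods of all fourteen tori.

*$C$ is a block.* Cut along the hypersurfaces $\Sigma\times\partial H_j'$, and then along the $\partial H_i\times H_j'$. Inside $H_i\times H_j'$, the tori are walls in disjoint hypersurfaces of the form $(\text{curve})\times H_j'$ or $H_i\times(\text{curve})$. Cut along the two sides of a thin product neighbourhood of each of these.

All cutting hypersurfaces miss the tori. They are aspherical and injective in $\Sigma\times\Sigma'$, hence injective in every subspace containing them. The final pieces are products of aspherical surfaces, or drilled products as in Lemma 2.1. Three applications of gluing show that $C$ is a block.

*Filling.* Give $\Sigma\times\Sigma'$ the product spin structure in which $a_1$ has the same type as $c$ and all other standard curves are bounding. Each boundary torus of $C$ has a basis consisting of the two factors, pushed off with the product framing, and the meridian $\mu$. Note that $\epsilon(\mu)=1$.

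At each of the first twelve, with source $x$ and target $y$, glue in $E\times S^1$ by
$$m=x,\qquad s=\mu,\qquad \ell=y\ \text{ or }\ \ell=y+x.$$
At least one of $x,y$ is bounding, so we can choose $\ell$ with $\epsilon(\ell)=1$. The result is a spin block $D$ with two admissible boundary tori.

Since $T$ is admissible, $c$ extends to a basis $(c,e_2,e_3)$ with $\epsilon(e_2)=\epsilon(e_3)=1$. Sending this basis to $(a_1,a_2',\mu)$ identifies $T$, as a spin manifold, with the boundary component at $a_1\times a_2'$.

*The group.* Work in $\Gamma=\pi_1D/\langle\!\langle c\rangle\!\rangle$. Fix $p\in P$ and $p'\in P'$. Regard the standard curves as lying in $\Sigma\times\{p'\}$ and $\{p\}\times\Sigma'$. We claim:

> If $a_i$ is trivial in $\Gamma$, then so are $a_i'$, $b_i'$, and the groups of the two copies of $E\times S^1$ inserted in $H_i\times H_i'$.

Drop the index $i$. A pushed-off source is $a^\pm\times\{q'\}$ with $q'\in H'\setminus(a'\cup b')$. Move $q'$ to $p'$ within $H'\cup P'$, avoiding $a'\cup b'$. This shows that the source is freely homotopic in $C$ to $a$. So $m$ dies in both copies of $E\times S^1$, and hence so do $\ell$ and the targets.

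The pushed-off targets have the form $\{q\}\times a'$ and $\{q\}\times b'$, with $q$ just outside the annulus bounded by $a^\pm$. Moving $q$ to $p$ within $H\cup P$, outside this annulus, shows that $a'$ and $b'$ die.

Let $b''$ be a disjoint parallel copy of $b'$. The torus $b\times b''$ meets $a^+\times a'$ once transversely and misses the other thirteen tori. So the meridian of $a^+\times a'$ is a commutator of two loops, one of which is freely homotopic to $b'$. Hence this meridian dies. Using a parallel copy of $a'$, so does the meridian of $a^-\times b'$. This proves the claim.

Symmetrically, if $a_i'$ dies, then so do $a_{i+1}$, $b_{i+1}$, and the groups inserted in $H_{i+1}\times H_i'$.

Now $c$ is freely homotopic to $a_1$. Following the cycle
$$a_1\Rightarrow a_1',b_1'\Rightarrow a_2,b_2\Rightarrow a_2',b_2'\Rightarrow a_3,b_3\Rightarrow a_3',b_3'\Rightarrow a_1,b_1,$$
we kill all standard curves and all twelve inserted groups. The two remaining meridians die because of the dual tori $b_1\times b_2'$ and $b_2\times b_3'$. So $\Gamma$ is a quotient of $\pi_1(\Sigma\times\Sigma')$ in which all standard curves die. Thus $\Gamma=1$. ∎

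**Lemma 4.2.** *Let $\gamma$ be an essential simple closed curve on a closed connected orientable surface $S$. Then $\{\gamma\}$ suffices for $S\times S^1$.*

*Proof.* By Proposition 4.1, and Lemma 3.2 with $S'=\gamma$, the set $\pi_1S$ suffices. Let $\delta_1,\dots,\delta_{2g}$ be standard curves on $S$, and let $d$ be the circle factor. The groups of the walls $\delta_k\times S^1$ together suffice. By Proposition 4.1 we may trade each of these walls for $d$. So $\{d\}$ suffices, and hence so does $\pi_1(\gamma\times S^1)$. Trade this wall for $\gamma$. ∎

## 5. Refilling the four-dimensional tile

**Lemma 5.1.** *Let $n\ge4$, write $Y^{n-1}=A\cup A^*$, and put $S=\partial A$. If $\pi_1S$ suffices for $S\times S^1$, then $\pi_1\partial X^n$ suffices for $\partial X^n$.*

*Proof.* Let $A_0$ be $A^*$ minus an open collar of its boundary. Then $A_0\times S^1$ lies in the interior of $X^n$. Its boundary $S\times S^1$ is a wall, because it is injective in $Y^{n-1}\times S^1$. By cutting, $Z=X^n\setminus\operatorname{int}(A_0\times S^1)$ is a block. It is homotopy equivalent to $A\cup_S(S\times S^1)$.

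If $n=4$, restrict the spin structure of $X^4$ to $Z$. If necessary, change it by the class pulled back from $S^1$, so that the circle factor is bounding. This class vanishes on $\partial X^4$.

Fill $S\times S^1$ with a block $W$ given by the hypothesis. A homomorphism to a finite group that kills $\pi_1\partial X^n$ kills $\pi_1A$ and $\pi_1S$, and hence kills $\pi_1W$. These groups generate. ∎

A 2-tile is a one-holed torus. Call its non-separating curve $Y^1\times\{0\}$ an *elementary curve*. Two tiles of dimension at least 3 that share a codimension-one face share an elementary curve.

**Proposition 5.2.** *If $e$ is an elementary curve in $\partial X^4$, then $\{e\}$ suffices for $\partial X^4$.*

*Proof.* By Lemmas 4.2 and 5.1, $\pi_1\partial X^4$ suffices. By Lemma 2.2, this group is normally generated by the groups of the 3-tiles $X_1,\dots,X_k$. Order these so that $e_1=e$ lies in $\partial X_1$, and each later $\partial X_j$ contains an elementary curve $e_j$ that lies in an earlier tile.

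It is enough to show that if $R\cup\pi_1X_j$ suffices, then so does $R\cup\{e_j\}$. We can then apply this for $j=k,\dots,1$.

The tile $X_j$ is a quotient of $Y^2\times[-1,1]$. It contains the walls $Y^2\times\{0\}$ and $e'\times S^1$, where $e'$ is an elementary curve in the half $A^*$ of $Y^2$. Their groups normally generate $\pi_1X_j$. Trade $e'\times S^1$ for $e'\times\{0\}$, which lies in the other wall. So $R\cup\pi_1(Y^2\times\{0\})$ suffices.

The curve $e_j$ lies in $A\times\{1\}$ or $A\times\{-1\}$, so it is freely homotopic to an elementary curve of $Y^2\times\{0\}$. By Lemma 4.2 we may trade that wall for this curve. ∎

## 6. A block with no finite quotients

**Proposition 6.1.** *There is a spin 4-dimensional block $B^4$ whose boundary is an admissible 3-torus and whose fundamental group is profinitely trivial.*

*Proof.* Higman's group
$$G=\langle x_i,\ i\in\mathbb Z/4\mid x_i^{-1}x_{i+1}x_i=x_{i+1}^2\rangle$$
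is profinitely trivial, and its generators have infinite order [Hig]. Its presentation complex is aspherical and acyclic [DV]. Let $U$ be an orientable 4-dimensional handlebody realizing this presentation. Then $\partial U$ is a homology sphere, and $\pi_1\partial U\to G$ is onto.

*Step 1: a closed manifold containing $U$.* Choose a knot in $\partial U$ representing $x_1$. The frontier of its regular neighbourhood in $U$ is a properly embedded solid torus $V=S^1\times D^2$. It separates $U$, and one side $U_1$ is homeomorphic to $U$. Let $Q\subset V$ be the separating annulus $S^1\times(\text{diameter})$, with core $c$.

Triangulate the triple $(U,V,Q)$. Cone off the boundaries with a single vertex $v$, obtaining complexes $K\supset K_V\supset K_Q$. Note that $\pi_1K=1$. By (H2), $v$ has a small neighbourhood in $(h(K),h(K_V),h(K_Q))$ that is the cone on $(\partial U,\partial V,\partial Q)$. Replace it by a copy of $(U,V,Q)$. We obtain closed manifolds
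$$J^4\supset Y^{\phantom{3}}\!\!\supset F,$$
where $Y$ is a separating hypersurface in $J$ and $F$ is a separating surface in $Y$. By (H3), $J$ is a union of two spin manifolds along a homology sphere, so it is spin.

*Step 2: $J$, $Y$ and $F$ are connected and aspherical, and $Y$ and $F$ are injective in $J$.* Let $\widetilde U$ be the universal cover of $U$. Let $\widetilde K$ be $\widetilde U$ with its boundary coned to a single vertex. The map $h(\widetilde K)\to h(K)$ is a $G$-covering away from $v$. Replacing the cone neighbourhood upstairs by $\widetilde U$ gives a $G$-covering $\widetilde J\to J$. Since $\widetilde U$ is contractible, $\widetilde J\simeq h(\widetilde K)$.

Choose components $\widetilde Q\subset\widetilde V$ of the preimages of $Q\subset V$ in $\widetilde U$. They are contractible, since $x_1$ has infinite order. Coning their boundaries gives connected subcomplexes $\widetilde K_Q\subset\widetilde K_V\subset\widetilde K$. The same replacement gives infinite cyclic covers $\widetilde F\subset\widetilde Y$ of $F\subset Y$ inside $\widetilde J$. Compatibly with inclusions,
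$$\widetilde F\simeq h(\widetilde K_Q),\qquad\widetilde Y\simeq h(\widetilde K_V),\qquad\widetilde J\simeq h(\widetilde K).$$
By (H1), these spaces are connected and aspherical, and the inclusions are injective.

A loop in $Y$ that is null-homotopic in $J$ lifts to a loop in $\widetilde Y$, because the deck group $\mathbb Z$ injects into $G$. The lift is null-homotopic in $\widetilde J$, hence in $\widetilde Y$. The same argument applies to $F$. This proves Step 2.

So $Y$ is a wall in $J$, and $F$ is a wall in $Y$. The simple closed curve $c\subset F$ is essential, since it maps to $x_1\in G$.

*Step 3: construction of $B^4$.* Order the 4-tiles $X_1,X_2,\dots$ of $h(K)$ so that $\partial X_1$ contains an elementary curve $e_1\subset F$, and each later $\partial X_j$ contains an elementary curve $e_j$ lying in an earlier tile. By Proposition 5.2, we can replace each shrunken $X_j$ by a spin block $Z_j$ with $\pi_1Z_j/\langle\!\langle e_j\rangle\!\rangle$ profinitely trivial. By Lemma 2.3, the result $J'$ is a closed aspherical spin manifold. The hypersurface $Y$ misses the shrunken tiles, so it is a wall in $J'$.

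Drill $F$ from a thin product neighbourhood of $Y$ in $J'$. This gives a spin block with boundary $F\times S^1$.

By Lemma 4.2, $F\times S^1$ bounds a spin block $W$ with $\pi_1W/\langle\!\langle c\rangle\!\rangle$ profinitely trivial. Apply Lemma 3.1 to $W$ and the wall $c\times S^1$, inserting the block $D$ of Proposition 4.1 for the class $c$. We get a spin block $W^+$ with boundary $(F\times S^1)\sqcup T'$, and $\pi_1W^+/\langle\!\langle c\rangle\!\rangle$ is profinitely trivial.

Let $B^4$ be the union of $W^+$ and the drilled $J'$ along $F\times S^1$. It is a spin block with admissible boundary $T'$.

*Step 4: finite quotients.* Let $\rho$ be a homomorphism from $\pi_1B^4$ to a finite group. The manifold $B^4$ contains a slightly shrunken copy of $U_1$, whose group is $G$. The curve $c\subset F\times S^1$ is freely homotopic into this copy. Hence $\rho(c)=1$, and $\rho$ kills $\pi_1W^+$. As in (1), $\rho$ factors through $\pi_1J'/\langle\!\langle\pi_1F\rangle\!\rangle$.

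Therefore $\rho$ kills $e_1$, hence $\pi_1Z_1$, hence every elementary curve in $\partial X_1$. By induction it kills every $\pi_1Z_j$. It also kills $\pi_1U=G$. By Lemma 2.3, it factors through $\pi_1K=1$. ∎

## 7. Refilling the tile in all dimensions

**Lemma 7.1.** *For every $n\ge4$ there is a smooth block $B^n$ with boundary $T^{n-1}$ and profinitely trivial fundamental group.*

*Proof.* We argue by induction, starting from Proposition 6.1. Let $n\ge5$ and $Z=B^{n-1}\times S^1$. Drill the coordinate wall $S=T^{n-3}\times S^1\subset T^{n-2}\times S^1$ from a collar of $\partial Z$. The new boundary torus has a basis $u_1,\dots,u_{n-3},s,\mu$, where $s$ is the circle factor of $Z$ and $\mu$ is the meridian. Glue in a second copy of $B^{n-1}\times S^1$ by a permutation of coordinates that sends its circle factor to $u_1$.

A homomorphism to a finite group kills both copies of $\pi_1B^{n-1}$. The first copy contains $u_1$, so the homomorphism kills the whole group of the inserted block. By (1), it factors through $\pi_1Z/\langle\!\langle\pi_1S\rangle\!\rangle$. This is a quotient of $\pi_1B^{n-1}$, so the homomorphism is trivial. ∎

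We define *wall-generated* manifolds by induction on dimension. The circle is wall-generated. A closed connected orientable aspherical manifold of dimension at least 2 is wall-generated if its group is normally generated by the groups of finitely many wall-generated walls.

Closed orientable surfaces of positive genus are wall-generated. If $S$ is wall-generated, then so is $S\times S^1$, by induction on $\dim S$.

**Lemma 7.2.** *If $S$ is wall-generated, $k\ge1$ and $\dim S+k\ge3$, then the empty set suffices for $S\times T^k$.*

*Proof.* Induct on $\dim S$. If $S$ is a circle, use Proposition 6.1 and Lemma 7.1.

Otherwise, let $S_1,\dots,S_r$ be walls as in the definition. By induction, the empty set suffices for each $S_i\times T^{k+1}$. Apply Lemma 3.2 to the wall $S_1\times T^{k-1}$ in $S\times T^{k-1}$. It shows that $\pi_1(S\times T^k)$ suffices for $S\times T^k$. This group is normally generated by the groups of the walls $S_i\times T^k$. Trade each of them for the empty set. ∎

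**Lemma 7.3.** *For $m\ge2$, the group $\pi_1X^m$ is normally generated by the groups of finitely many wall-generated walls. Consequently $h(L)$ is wall-generated whenever $L$ is a PL $m$-sphere.*

*Proof.* For each $m$, the second statement follows from the first by Lemma 2.2. For $m=2$, use the circles $Y^1\times\{0\}$ and $t$.

For $m\ge3$, the wall $Y^{m-1}\times\{0\}$ is wall-generated by induction. Let $S'$ be a wall-generated wall in a tile of $A^*\subset Y^{m-1}$. Then $S'\times S^1$ is a wall in $X^m$, since it is injective in $Y^{m-1}\times S^1$. It is wall-generated and contains a circle $t$. The groups of these two walls normally generate $\pi_1X^m$. ∎

**Proposition 7.4.** *For every $n\ge4$, the empty set suffices for $\partial X^n$.*

*Proof.* The manifold $S=\partial A$ of Lemma 5.1 is the preimage of an $(n-2)$-sphere, so it is wall-generated. By Lemmas 7.2 and 5.1, $\pi_1\partial X^n$ suffices. By Lemma 7.3, this group is normally generated by the groups of finitely many wall-generated walls. By Lemma 7.2, each can be traded for the empty set. ∎

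## 8. Proofs of the theorems

### Proof of Theorem C

Replace every shrunken tile of $h(K)$ by a block with profinitely trivial group, using Proposition 7.4. By Lemma 2.3, with $U$ a ball, the result $N$ is aspherical.

The map $f$ extends over each inserted block with image in the corresponding simplex. The resulting map $N\to K$ still has degree one. By Lemma 2.3 it is onto on fundamental groups, and the kernel is normally generated by images of profinitely trivial groups. So it induces an isomorphism of profinite completions.

For the last assertion, take the double of the smooth block $B^n$. Its group is generated by two profinitely trivial subgroups. ∎

### Proof of Theorem A

Let $P$ be the $E_8$ plumbing, and let $K=P\cup\operatorname{cone}(\partial P)$. This complex is simply connected. By Freedman [Fr], the homology sphere $\partial P$ bounds a compact contractible topological 4-manifold $\Delta$. Replacing the cone neighbourhood in $h(K)$ by $\Delta$ does not change the homotopy type. The result is the aspherical manifold of [DJ]. By (H3), it is smooth and spin outside $\Delta$.

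Use Proposition 7.4 to replace every shrunken tile by a spin block with profinitely trivial group, matching the spin structures. Call the result $N$. By Lemma 2.3, $N$ is aspherical and $\pi_1N$ is profinitely trivial. So the only finite cover of $N$ is $N$ itself.

The manifold $N_0=N\setminus\operatorname{int}\Delta$ is smooth and spin, with boundary $\partial P$. Hence $w_2(N)=0$. Rokhlin's theorem says that a closed smooth spin 4-manifold has signature divisible by 16. Applied to $N_0\cup(-P)$, it gives
$$\sigma(N)\equiv8\pmod{16}.$$

We finish with the argument of [ME]. Let $M$ be a closed 4-manifold with $\pi_1M\cong\pi_1N$ and $\chi(M)\le\chi(N)$. It is orientable, since it has no double cover. With coefficients in any field, the classifying map $g:M\to N$ is an isomorphism on $H^1$ and injective on $H^2$. Since $\chi=2-2b_1+b_2$, it is an isomorphism on $H^2$.

Over $\mathbb Z/2$, every class in $H^2(M)$ therefore has square zero, so $w_2(M)=0$. Over $\mathbb R$, the intersection form of $M$ is $\deg g$ times that of $N$. It is nondegenerate and of positive rank, so $\deg g\neq0$ and $\sigma(M)=\pm\sigma(N)$. By Rokhlin's theorem, $M$ is not smoothable.

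Finally, a triangulated topological 4-manifold is PL by the three-dimensional Poincaré conjecture, and hence smoothable; see [DFL, §1]. ∎

### Proof of Theorem B

Cohomology now has $\mathbb Z/2$ coefficients, and $\operatorname{ks}$ denotes the Kirby–Siebenmann class. We use three published results.

* **[GS, Ma]** A closed manifold of dimension at least 5 with $Sq^1\operatorname{ks}\ne0$ is not triangulable.
* **[KS]** Concordance classes of PL structures on a closed PL manifold $V$ of dimension at least 5 correspond to classes $x\in H^3(V)$. If two PL manifolds are glued along structures on $V$ that differ by $x$, then the union has $\operatorname{ks}=\delta x$, where $\delta$ is the Mayer–Vietoris coboundary.
* **[DJW]** Let $W$ be a compact connected oriented PL manifold with connected aspherical boundary. Removing an open cone neighbourhood of the cone point from $h(W\cup\operatorname{cone}\partial W)$ gives a block with boundary $\partial W$. This block maps to $W$ by a map that is the identity on the boundary.

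*Step 1: a 6-manifold.* This step is a variant of the construction in [DFL]. Let $M_0=h(\mathbb{RP}^3\times D^3)$. It is a block with boundary $V=h(\mathbb{RP}^3\times S^2)$. Let $u\in H^1(M_0)$ be the pullback of the generator. Degree one maps are injective on cohomology, so $u^2|_V\ne0$. Choose $x\in H^3(V)$ with $\langle u^2x,[V]\rangle=1$. Let $V_x$ be the corresponding PL structure. It is smoothable because $\dim V=5$.

The group $\Omega_5^{SO}(B\mathbb Z/2)$ is detected by Stiefel–Whitney numbers involving powers of $u$ [CF]. These numbers are topological invariants, and they vanish for $(V,u)=\partial(M_0,u)$. So $V_x$ bounds a compact connected oriented smooth manifold $W$ over which $u$ extends. Let $M_1$ be the block obtained from $W$ by [DJW], and put $M=M_0\cup_VM_1$.

Then $M$ is a closed orientable aspherical topological 6-manifold, and $u$ extends over $M$. We have
$$\langle u^2\operatorname{ks}(M),[M]\rangle=\langle u^2x,[V]\rangle=1.$$
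Since $M$ is orientable, $Sq^1$ vanishes on $H^5(M)$. Applying this to $u\operatorname{ks}(M)$ gives $u\,Sq^1\operatorname{ks}(M)=u^2\operatorname{ks}(M)$. Hence $Sq^1\operatorname{ks}(M)\ne0$.

*Step 2: for suitable triangulations, $M$ is wall-generated.* In the interiors of $\mathbb{RP}^3\times D^3$ and of $W$, choose disjoint embedded circles that normally generate the fundamental groups. The boundary of the tubular neighbourhood of each circle contains a standard chain
$$S^1\times S^1\subset S^1\times S^2\subset S^1\times S^3\subset S^1\times S^4.$$
Choose the two triangulations in Step 1 so that these are subcomplexes.

By (H1) and (H2), each $h(S^1\times S^j)$ is a wall in the next. The first is a surface of positive genus, so it is wall-generated. By Lemma 2.2, the group of each later one is normally generated by the groups of its predecessor and of its tiles. Lemma 7.3 and induction show that $h(S^1\times S^4)$ is wall-generated.

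By the same two lemmas, $\pi_1M_0$ and
$$\pi_1M/\langle\!\langle\pi_1M_0\rangle\!\rangle=\pi_1h(W\cup\operatorname{cone}V_x)$$
are normally generated by the groups of the walls $h(S^1\times S^4)$ and of finitely many wall-generated walls inside 6-tiles. Take the deleted cone neighbourhood small enough to miss them all. They are injective in $M_0$ or $M_1$, hence in $M$. So $\pi_1M$ is normally generated by the groups of wall-generated PL walls $S_1,\dots,S_r$.

*Step 3.* Choose distinct points $\theta_0,\dots,\theta_r\in S^1$. For $i\ge1$, drill $S_i$ from a thin product neighbourhood of $M\times\{\theta_i\}$ in $M\times S^1$. Fill each new boundary $S_i\times S^1$ with a block having profinitely trivial group, using Lemma 7.2. The result $N^7$ is a closed aspherical manifold. As in (1), every finite quotient of $\pi_1N^7$ factors through
$$\pi_1(M\times S^1)/\langle\!\langle\pi_1S_1,\dots,\pi_1S_r\rangle\!\rangle=\pi_1S^1.$$

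Thus $\pi_1(M\times\{\theta_0\})$ dies in every finite quotient of $\pi_1(N^7\times T^{n-7})$. Every finite cover of $N^7\times T^{n-7}$ therefore contains an open copy of $M\times\mathbb R^{n-6}$. It has $Sq^1\operatorname{ks}\ne0$, so it is not triangulable. ∎

### Remarks

**Remark 8.1.** Our groups are not residually finite, and some restriction on the groups is unavoidable. Suppose the group of a closed aspherical manifold is good in the sense of Serre. Then every positive-degree mod 2 class dies in a finite cover, so in dimension at least 5 some finite cover is PL. Virtually compact special groups are good [MZ]. Hence the particular virtually special manifolds studied in [LR] are virtually triangulable.

**Remark 8.2.** The obstruction used for Theorem B cannot decide dimension 6. On a closed orientable 6-manifold, consider the symmetric form $(v,w)\mapsto vw\operatorname{ks}$ on $H^1$. Its diagonal is linear and vanishes on the radical. So there is a class $u$ with $v^2\operatorname{ks}=uv\operatorname{ks}$ for all $v$. It follows that $Sq^1\operatorname{ks}=u\operatorname{ks}$, which dies in a cover of degree at most 2.

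**Remark 8.3.** For PL structures there is no gap in dimensions. Let $N$ be as in Theorem A, so that $\operatorname{ks}(N)=\sigma(N)/8\neq0$ in $\mathbb Z/2$. For $n\ge4$, every finite cover of $N\times T^{n-4}$ is homeomorphic to $N\times T^{n-4}$, and so has no PL structure.
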